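\documentclass[a4paper,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,mathrsfs,amssymb}
\usepackage{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sQ}{{\mathsf Q}}
\newcommand{\im}{{\rm i}}
\newcommand{\uno}{{\bf 1}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
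\newcommand{\norma}[1]{\left\|#1\right\|}
\newcommand{\sleq}{\preceq}
\newcommand{\sgeq}{\succeq}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Perpetual adiabatic invariance for the 1-d Schr\"odinger
  equation with slow periodic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider a quantum particle on $\R$ in a polynomial potential of
degree $2l\geq4$, whose coefficients are periodic functions of the slow
time $\epsilon t$ with oscillations of arbitrary size. We prove the
quantum counterpart of Arnold's theorem on perpetual adiabatic
invariance: under Arnold's twist condition, the quantum action changes
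by at most $C\epsilon$ over infinite times, with $C$ independent of
$\hbar\in(0,1]$. This holds for $\epsilon$ outside a set whose measure
in $(0,\epsilon_0)$ is $O((\epsilon_0\hbar)^N)$, with $N$ arbitrary. In
particular, for most $\epsilon$, the quantum adiabatic theorem is valid
for all times. The proof combines a pseudodifferential normal form with
the quantization of KAM tori.
\end{abstract}

\section{Introduction}

This paper concerns the behaviour, over infinite times, of the
solutions of
\begin{align}
\label{schro}
\im\hbar\,\partial_t\psi&=H(\epsilon t)\psi\ ,\quad x\in\R\ ,
\\
\label{H}
H(s)&:=-\hbar^2\partial_{xx}+V(x,s)\ ,
\end{align}
where $V$ is a confining polynomial of degree $2l\geq4$ in $x$, smooth
and $1$-periodic in $s$. Here $\epsilon$ is the speed of the forcing.
Its size is arbitrary, and the leading coefficient of $V$ may also
depend on time.

For the corresponding classical system, averaging shows that the action
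variable changes by $O(\epsilon)$ over times of order
$\epsilon^{-1}$. Arnold \cite{Arn62,Arn63} proved that, under a twist
condition, the same bound holds for all times.

We will prove that Arnold's theorem survives quantization. Denote by
$\hat I(s)$ the operator which equals $\hbar(j+\frac12)$ on the $j$-th
eigenfunction of $H(s)$. For most values of $\epsilon$, in any bounded
range of actions where the twist condition holds, $\hat I$ is conserved
up to $C\epsilon$ in operator norm, \emph{uniformly in $t\in\R$ and in
$\hbar\in(0,1]$}. No relation between $\epsilon$ and $\hbar$ is
assumed. For fixed $\hbar$ we obtain that an eigenstate follows the
instantaneous eigenstate forever. For $\hbar\to0$ we obtain that the
tunnelling through Arnold's invariant tori never accumulates.

The main restriction is that some values of $\epsilon$ are excluded.
They correspond to resonances between states of different action, a
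mechanism which is absent in the classical problem. Furthermore we only
treat periodic forcing.

The quantum adiabatic theorem goes back to \cite{BF28,Kat50}. It deals
with fixed $\hbar$ and times of order $\epsilon^{-1}$. The expansions
of \cite{JP91,Nen93} reduce the error per period to any power of
$\epsilon$, or to an exponentially small quantity, and thus give much
longer, but finite, times. The adiabatic and the semiclassical limits
do not commute: for $\hbar\ll\epsilon$ about $\epsilon/\hbar$ levels
get mixed already in one period. For the joint limit over finite slow
times we refer to \cite{Ber84,Kar90}. The problem of finding the
quantum counterparts of the theorems of averaging and KAM theory is
discussed by Kuksin and Neishtadt in \cite{KN13}, whose Sect.~6 is
devoted to the adiabatic theorem in the semiclassical limit.

Control over infinite times is usually obtained from reducibility, see
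e.g.\ \cite{DS96,BG01,Bam18} for small perturbations and \cite{FM19}
for fast forcing. These results are for fixed $\hbar$ and do not cover
a large slow forcing. The ``eternal adiabaticity'' of \cite{BFN21}
concerns time independent generators. On the semiclassical side, KAM
tori carry very accurate quasimodes \cite{Pop00}, which again give
finite times. For almost every member of suitable families of
autonomous operators, these quasimodes were used in \cite{Gom23,GH22}
to disprove quantum ergodicity and to find eigenfunctions with positive
mass on the tori. The role of KAM tori as barriers for the quantum
motion was studied numerically in \cite{GRR86}. To our knowledge, the
present result is the first adiabatic theorem for \eqref{schro} which is
uniform both in time and in $\hbar$.

The proof has two steps. First we construct \emph{barriers}, namely
almost invariant projectors which separate the low levels from the high
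ones. When $\hbar$ is larger than a fixed power of $\epsilon$, and also
at high energy, they come from a normal form. This is a version,
uniform in $\hbar$, of the adiabatic iteration of \cite{Nen93}. We
obtain it by solving the homological equation at the level of symbols
along the periodic classical flow, as in \cite{Bam18} (the formula is
taken from \cite{BG93}). When $\hbar$ is smaller, the barriers are
obtained by quantizing Arnold's tori.

A barrier has a small leak at each period, and the second step is to
show that the leaks do not add up. The quasienergies of the states
lying below a barrier and those of the states lying above it move with
different velocities as $\epsilon^{-1}$ varies. So they are separated
for most $\epsilon$, and this yields a bound independent of the number
of periods. Comparing eigenvalue velocities is an idea used in
\cite{Has10,Gom23,GH22}, while sequences of barriers going to infinity
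appear in \cite{How89,KMP90}.

The new point is that the dynamics between two barriers is never put in
normal form. This is what allows uniformity in $\hbar$: as $\hbar\to0$
the classical resonant zones contain an unbounded number of levels, and
they are not close to an integrable system in any sense useful for
reducibility.

\vskip10pt

Sect.~\ref{main} contains the statements. The normal form is
constructed in Sect.~\ref{nf} and the barriers in Sect.~\ref{bar}. In
Sect.~\ref{nonres} we estimate the measure of the resonant values of
$\epsilon$ and prove confinement for the other values. The proof is
concluded in Sect.~\ref{end}. The appendices contain the classical
ingredients and three lemmas on operators.

\section{Statement of the Main Result}\label{main}

Let $\T:=\R/\Z$, let $l\geq2$ be an integer and assume
\begin{equation}
\label{V}
V(x,s)=\sum_{k=0}^{2l}a_k(s)x^k\ ,\quad a_k\in C^\infty(\T;\R)\ ,\quad
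a_{2l}>0\ .
\end{equation}
We put $s=\epsilon t$, $\tau=\epsilon^{-1}$, and denote by a dot the
derivative with respect to $s$, so that \eqref{schro} becomes
\begin{equation}
\label{slow}
\im\hbar\dot\psi=\tau H(s)\psi\ .
\end{equation}
The domain of $H(s)$ is independent of $s$, so \eqref{slow} has a
unitary propagator $U(s,s')$ (\cite{RS75}, Theorem X.70). The
eigenvalues $\lambda_0(s)<\lambda_1(s)<\dots$ of $H(s)$ are simple. We
choose the normalized eigenfunctions $e_j(s)$ real and positive near
$+\infty$. Then they are smooth and periodic in $s$. We denote by
$\Pi_j(s)$ the orthogonal projector on the span of
$e_0(s),\dots,e_{j-1}(s)$, with $\Pi_0=0$.

\begin{definition}
The quantum action is the operator $\hat I(s)$ defined by
$\hat I(s)e_j(s)=\hbar(j+\frac12)e_j(s)$.
\end{definition}

The classical Hamiltonian and the classical action are
$$
h(x,\xi,s):=\xi^2+V(x,s)\ ,\qquad
I(E,s):=\frac1{2\pi}\left|\{(x,\xi)\ :\ h(x,\xi,s)\leq E\}\right|\ .
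$$
Let $E_*(s)$ be the largest critical value of $V(\cdot,s)$ and put
$I_*:=\max_sI(E_*(s),s)$. For $I>I_*$ the inverse $E(I,s)$ of
$I(\cdot,s)$ is smooth, and the level set $h=E(I,s)$ is a single
periodic orbit of the system with frozen $s$. Arnold's twist condition
at $I$ is
\begin{equation}
\label{twist}
\bar E''(I)\neq0\ ,\qquad \bar E(I):=\int_0^1E(I,s)\,ds\ .
\end{equation}
In the following a bar will always denote the average over $s$.

Our result is the following.

\begin{theorem}
\label{m.1}
Let $\cJ\subset(I_*,\infty)$ be a compact interval on which
\eqref{twist} holds, and let $N\geq2$. There exist $\epsilon_*,C>0$
and, for every $\hbar\in(0,1]$, a measurable set
$\cE_\hbar\subset(0,\epsilon_*)$ with the following property. If
$\epsilon\in(0,\epsilon_*)\setminus\cE_\hbar$, and $f:[0,\infty)\to\R$
is Lipschitz and constant on each side of $\cJ$, then
\begin{equation}
\label{perp}
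\sup_{s,s'\in\R}\norma{U(s,s')^*f(\hat I(s))U(s,s')-f(\hat I(s'))}
\leq C\epsilon\Lip f\ .
\end{equation}
Furthermore
\begin{itemize}
\item[1.] $|\cE_\hbar\cap(0,\epsilon_0)|\leq C(\epsilon_0\hbar)^N$ for
  all $\epsilon_0\leq\epsilon_*$;
\item[2.] if $\epsilon\in(0,\epsilon_*)\setminus\cE_\hbar$,
  $\hbar\leq\epsilon^9$, and $I,I'\in\cJ$ fulfill $I'-I\geq C\epsilon$,
  then
$$
\sup_{s,s'\in\R}\norma{\uno_{\{\hat I(s)>I'\}}\,U(s,s')\,
\uno_{\{\hat I(s')\leq I\}}}\leq C\hbar^N\ .
$$
\end{itemize}
\end{theorem}

\begin{remark}
The basic choice is $f(I)=I$ on $\cJ$. Then \eqref{perp} is Arnold's
estimate, with the operator norm in place of the supremum over the
initial data.
\end{remark}

\begin{remark}
By the Borel--Cantelli lemma, for almost every $\epsilon<\epsilon_*$
the conclusions hold for $\hbar=1/n$ and all large $n$. We do not study
the dynamics for $\epsilon\in\cE_\hbar$. We expect that for a generic
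$V$ some values of $\epsilon$ must be excluded, but we do not prove it.
\end{remark}

For fixed $\hbar$, neither the twist condition nor the restriction to
$I>I_*$ is needed.

\begin{theorem}
\label{m.2}
Fix $\hbar\in(0,1]$, $j\geq0$ and $N\geq2$. There exist
$\epsilon_*,C>0$ and a set $\cE$, with $|\cE\cap(0,\epsilon_0)|\leq
C\epsilon_0^N$ for all $\epsilon_0\leq\epsilon_*$, such that for
$\epsilon\in(0,\epsilon_*)\setminus\cE$
$$
\sup_{s,s'\in\R}\ \min_{\vartheta\in\R}
\norma{U(s,s')e_j(s')-e^{\im\vartheta}e_j(s)}\leq C\epsilon\ .
$$
\end{theorem}

The twist condition can also be dropped uniformly in $\hbar$, if one
gives up the rate.

\begin{corollary}
\label{m.3}
Let $f\in C([0,\infty))$ be constant on $[0,I_*]$ and have a finite
limit at infinity. For any $\delta>0$ and $N\geq2$ there exist
$\epsilon_*$, $C$ and sets $\cE_\hbar$ as in item 1, such that the
l.h.s.\ of \eqref{perp} is at most $\delta$ for all $\hbar\in(0,1]$ and
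$\epsilon\in(0,\epsilon_*)\setminus\cE_\hbar$.
\end{corollary}

\begin{example}
(Homogeneous oscillators) If $V=a(s)x^{2l}$, then $I_*=0$ and
$\bar E(I)=cI^{2l/(l+1)}$. Theorem \ref{m.1} applies to every compact
interval in $(0,\infty)$.
\end{example}

\begin{example}
(Duffing oscillator) Let $V=x^4+b(s)x^2+c(s)x$, with arbitrary smooth
periodic $b,c$. The twist condition holds in $(I_*,\infty)$ outside a
discrete set (see the proof of Corollary \ref{m.3}). Below $I_*$ the
classical orbits may cross a separatrix, and no assumption is made on
that region. If $b>0$ then $I_*=0$.
\end{example}

\section{A normal form uniform in $\hbar$}\label{nf}

In this section $\cJ$ is any compact interval in $(I_*,\infty)$, and
\eqref{twist} is not used. We put
$$
\Lambda:=\{j\geq1\ :\ \dist(\hbar j,\cJ)\leq2\hbar\}\ .
$$
We write $a\sleq b$ if $a\leq Cb$ with $C$ independent of
$\epsilon,\hbar,s$ and of the indices of the levels. The constant may
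depend on $N$ and on the exponents in the formula. We write
$O(\hbar^\infty)$ for a quantity which is $\sleq\hbar^k$ for all $k$.

\subsection{Some semiclassical calculus}

We denote by $\Op(a)$ the $\hbar$-Weyl quantization of $a(x,\xi)$ and
by $\sS$ the Schwartz space.

\begin{definition}
$\cO$ is the space of the families $\Op(a)$, where $a$ is a smooth map
from $\T\times[0,1]\ni(s,\epsilon)$ to $\sS(\R^2)$, which may depend on
$\hbar\in(0,1]$ and is bounded, with all its derivatives, uniformly in
$\hbar$. A family is negligible if it belongs to $\hbar^k\cO$ for all
$k$.
\end{definition}

We will use the following standard facts, see \cite{DS99,Zwo12}.

\begin{itemize}
\item[(S1)] The elements of $\cO$ are uniformly bounded on $L^2$. If
  $X\in\cO$, and $Y\in\cO$ or $Y=H$, then $XY$, $YX$ and
  $\hbar^{-1}[X,Y]$ are in $\cO$. Moreover
  $\frac\im\hbar[H,\Op(\chi)]\in\Op(L_h\chi)+\hbar\cO$, where $L_h$ is
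  the derivative along the flow $\Phi^t_h$ of $h$ with frozen $s$.
\item[(S2)] If $g(E,s,\epsilon)$ varies in a bounded subset of
  $C_c^\infty$, then $g(H)\in\Op(g(h))+\hbar\cO$. The higher order terms
  of the expansion of its symbol are combinations of the functions
  $(\partial_E^kg)(h)$, $k\geq1$.
\item[(S3)] (Egorov theorem) Let $k_t$, $t\in[0,1]$, be real symbols
  bounded in $\sS$, let $\kappa^t$ be their Hamiltonian flow, and let
  $\im\hbar\partial_t\cW_t=\Op(k_t)\cW_t$, $\cW_0=\uno$. If $a$ is
  bounded in $\sS$, or $a=h$, then
  $\cW_t^*\Op(a)\cW_t=\Op(a\circ\kappa^t+\hbar^2r)$, with $r$ bounded in
  $\sS$.
\item[(S4)] Let $g_1,g_2$ be real symbols, bounded with all their
  derivatives, and let $u_1,u_2\in C^\infty(\R)$ fulfill
  $|u_i^{(k)}|\sleq\hbar^{-k/8}$ for all $k\geq 0$. If the two sets
  $g_i^{-1}({\rm supp}\,u_i)$ are disjoint, then
  $\norma{u_1(\Op(g_1))u_2(\Op(g_2))}=O(\hbar^\infty)$. This is the
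  functional calculus at a scale $\hbar^\delta$ with $\delta<1/2$, see
  \cite{DS99}, Chapter 8, and \cite{Kus17}.
\end{itemize}

If the symbols in (S3) depend on $s$, then by Duhamel's formula the
substitution $\psi=\cW_1\varphi$ changes $\im\hbar\dot\psi=P\psi$ into
$\im\hbar\dot\varphi=P'\varphi$, where
\begin{equation}
\label{trasf}
P'=\cW_1^*P\cW_1-\im\hbar\cW_1^*\dot\cW_1\ ,\qquad
\im\hbar\cW_1^*\dot\cW_1=\int_0^1\cW_t^*\Op(\dot k_t)\cW_t\,dt\ .
\end{equation}
The second formula holds also for $\partial_\epsilon$. Together with
(S1) and (S3) it shows that $\cO$ is invariant under conjugation by
$e^{-\im tX/\hbar}$, for $X=X^*\in\cO$, uniformly in $|t|\leq1$.

The Bohr--Sommerfeld rule \cite{HR84} gives, for $j\in\Lambda$ and
$\hbar$ small,
\begin{equation}
\label{BS}
|\lambda_j(s)-E(\hbar j,s)|+|\lambda_{j-1}(s)-E(\hbar j,s)|\sleq\hbar\ ,
\end{equation}
\begin{equation}
\label{gap}
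\lambda_j(s)-\lambda_{j-1}(s)\sgeq\hbar\ .
\end{equation}
By simplicity and continuity of the eigenvalues, \eqref{gap} holds for
all $\hbar\in(0,1]$. No lower bound on the gaps outside $\Lambda$ will
be used in this section.

\begin{remark}
\label{ideal}
A family is negligible if and only if its integral kernel is
$O(\hbar^\infty)$ in $\sS$, together with all its derivatives in
$(s,\epsilon)$. Let $z$ be bounded and at distance $\sgeq\hbar$ from
the spectrum. Then $(H-z)^{-1}$ and its $s$-derivatives act on $\sS$
with bounds which are polynomial in $\hbar^{-1}$. By \eqref{gap} and
the Riesz formula the same holds for $\Pi_j$, $j\in\Lambda$. Hence
multiplication by these operators preserves negligible families.
\end{remark}

\begin{definition}
\label{blocks}
Given an integer $w\geq1$, cut $\{0,1,2,\dots\}$ just before each point
of $\Lambda$ of the form $\min\Lambda+aw$, $a\in\Z$. The spectral
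projectors $Q_0(s),Q_1(s),\dots$ of $H(s)$ associated with the
resulting intervals, in increasing order, are the blocks of width $w$.
\end{definition}

There are $O(\hbar^{-1})$ blocks, and only the last one has infinite
rank.

\subsection{Solution of the homological equation}

\begin{lemma}
\label{hom}
Let $Y=Y^*\in\cO$, or $Y=\dot H$. There exists $X=X^*\in\cO$ such that
$Y-\frac\im\hbar[H,X]$ commutes with $\Pi_j$ for all $j\in\Lambda$.
\end{lemma}

\proof Fix a compact interval $\cJ'\subset(I_*,\infty)$ containing
$\cJ$ in its interior, and let $\cA$ be the annulus $I(h,s)\in\cJ'$.
Let $\zeta$ be a smooth function of $I(h,s)$, compactly supported in
$I>I_*$ and equal to $1$ on $\cA$. Let $y$ be the symbol of $Y$, let
$T=T(h,s)$ be the period of $\Phi^t_h$, and put
$$
\langle y\rangle:=\frac1T\int_0^Ty\circ\Phi_h^t\,dt\ ,\qquad
\chi:=\frac\zeta T\int_0^Tt\,(y-\langle y\rangle)\circ\Phi^t_h\,dt\ .
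$$
An integration by parts gives $L_h\chi=\zeta(y-\langle y\rangle)$. The
level sets of $h$ are connected, so $\zeta\langle y\rangle=z_0(h)$ with
$z_0$ as in (S2). By (S1) and (S2),
$$
Y-\frac\im\hbar[H,\Op(\chi)]=z_0(H)+\Op((1-\zeta)y)+\hbar Y_1\ ,\qquad
Y_1=Y_1^*\in\cO\ .
$$
We repeat the construction with $Y_1$, and so on, and take Borel sums.
This gives a selfadjoint $X'\in\cO$ and a real function $z$ such that
\begin{equation}
\label{hom.1}
Y-\frac\im\hbar[H,X']=z(H)+F\ ,
\end{equation}
where, up to a negligible operator, the symbol of $F$ vanishes on
$\cA$.

We claim that $[F,\Pi_j]$ is negligible, uniformly in $j\in\Lambda$.
For $\hbar$ bounded away from zero this holds because $\Pi_j$ has a
Schwartz kernel. For small $\hbar$, take $g_0(E,s)$ supported in the
interior of $E(\cJ',s)$ and equal to $1$ on an interval
$[E_-(s),E_+(s)]$ which contains $E(\cJ,s)$ in its interior. Take also
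a compactly supported $g(E,s)$, equal to $1$ near $[\min V,E_-]$ and to
$0$ near $[E_+,\infty)$. By \eqref{BS},
$$
\Pi_j=g(H)+g_0(H)\left(\Pi_j-g(H)\right)g_0(H)\ .
$$
By (S2), all the terms in the symbolic expansions of $[F,g(H)]$ and of
$Fg_0(H)$ vanish. The claim then follows from Remark \ref{ideal}.

Consider now the blocks of width $1$. By the claim, $Q_aFQ_b$ is
negligible for $a\neq b$. For $a<b$ define
$$
X_{ab}:=-\frac{\hbar}{2\pi}\oint(H-z)^{-1}Q_aFQ_b(H-z)^{-1}\,dz\ ,
$$
where the contour encloses exactly the eigenvalues of the block $Q_a$
and stays at distance $\sgeq\hbar$ from the spectrum. Taking matrix
elements one finds $\frac\im\hbar[H,X_{ab}]=Q_aFQ_b$. By Remark
\ref{ideal}, $X'':=\sum_{a<b}(X_{ab}+X_{ab}^*)$ is negligible. With
$X:=X'+X''$ one gets $Y-\frac\im\hbar[H,X]=z(H)+\sum_aQ_aFQ_a$. \qed

\begin{corollary}
\label{berry}
There exists $\Gamma=\Gamma^*\in\cO$ such that
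$\dot\Pi_j=-\frac\im\hbar[\Gamma,\Pi_j]$ for all $j\in\Lambda$. In
particular $\|\dot\Pi_j\|\sleq\hbar^{-1}$.
\end{corollary}

\proof Let $\Gamma$ be the operator $X$ given by Lemma \ref{hom} for
$Y=\dot H$. Then $[\dot H,\Pi_j]=\frac\im\hbar[H,[\Gamma,\Pi_j]]$.
Differentiating $[H,\Pi_j]=0$ we see that
$\dot\Pi_j+\frac\im\hbar[\Gamma,\Pi_j]$ commutes with $H$. It is also
off diagonal with respect to $\Pi_j$, so it vanishes. \qed

\subsection{The normal form theorem}

\begin{theorem}
\label{normal}
For every $n$ there is a unitary family $W(s)$, smooth and periodic in
$s$, such that $\psi=W\varphi$ changes \eqref{slow} into
\begin{equation}
\label{new}
\im\hbar\dot\varphi=(\tau H+R)\varphi\ ,\qquad R=R^*\in\cO\ ,
\end{equation}
with
\begin{equation}
\label{leak}
\Big\|\dot\Pi_j+\frac\im\hbar[\tau H+R,\Pi_j]\Big\|\sleq
\frac{\epsilon^n}{\hbar}\ ,\qquad j\in\Lambda\ .
\end{equation}
Moreover, for $f$ as in Theorem \ref{m.1} and for every $r\geq0$,
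\begin{align}
\label{W1}
\|[W,f(\hat I)]\|&\sleq\epsilon\Lip f\ ,
\\
\label{W2}
\norma{[W,\Pi_j]}&\sleq\hbar^{-1}\lambda_j^{-r}\qquad\text{if }
\lambda_j\geq1\ ,
\\
\label{W3}
\norma{(\uno-\Pi_k)W^{\pm1}\Pi_j}&\sleq(\epsilon+\hbar)^r\qquad
\text{if }j,k\in\Lambda,\ \hbar(k-j)\geq\tfrac12\ .
\end{align}
\end{theorem}

\proof We show by induction that one can obtain \eqref{new} with
$$
R=\Gamma+Z_n+\epsilon^nY_n\ ,
$$
where $Z_n,Y_n\in\cO$ are selfadjoint and $Z_n$ commutes with all the
$\Pi_j$, $j\in\Lambda$. By Corollary \ref{berry} this implies
\eqref{leak}. For $n=0$ take $W=\uno$, $Z_0=0$, $Y_0=-\Gamma$.

Given step $n$, let $X_{n+1}$ be given by Lemma \ref{hom} with $Y=Y_n$,
and transform by $\exp(-\im\epsilon^{n+1}X_{n+1}/\hbar)$. We use
\eqref{trasf} and Taylor's formula with integral remainder. The term
$\tau H$ becomes an element of
$\tau H-\epsilon^n\frac\im\hbar[H,X_{n+1}]+\epsilon^{2n+1}\cO$, the
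term $R$ changes by an element of $\epsilon^{n+1}\cO$, and the time
derivative contributes an element of $\epsilon^{n+1}\cO$. This is step
$n+1$, with
$Z_{n+1}=Z_n+\epsilon^n(Y_n-\frac\im\hbar[H,X_{n+1}])$.

Thus $W$ is the product of the operators
$\exp(-\im\epsilon^iX_i/\hbar)$, $1\leq i\leq n$, and for any bounded
$A$
$$
\norma{[W,A]}\leq\frac\epsilon\hbar\sum_i\norma{[X_i,A]}\ .
$$
For $X\in\cO$ one has $\|\ad_H^3X\|\sleq\hbar^3$. By \eqref{gap} and
Lemma \ref{sylv}, the blocks of width $1$ fulfill
$\norma{Q_aXQ_b}\sleq|a-b|^{-3}$ for $a\neq b$. Lemma \ref{lip} then
gives $\|[X,f(\hat I)]\|\sleq\hbar\Lip f$, whence \eqref{W1}. Since
$XH^r$ is bounded, $\norma{X(\uno-\Pi_j)}\sleq\lambda_j^{-r}$, whence
\eqref{W2}.

Finally $W^*HW-H=\epsilon Y$ with $Y\in\cO$, so that
$[H,WA]=W(\epsilon YA+[H,A])$. By induction
$\norma{\ad_H^rW}\sleq(\epsilon+\hbar)^r$, and the same holds for
$W^*$. Now \eqref{W3} follows from \eqref{gap} and Lemma \ref{sylv}.
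\qed

\section{Construction of the barriers}\label{bar}

From now on $W$ is either the identity, in which case $R=0$, or the
family given by Theorem \ref{normal}. The propagator of \eqref{new} is
$\tilde U(s,s')=W(s)^*U(s,s')W(s')$. For a family $B(s)$ with Schwartz
kernel, smooth and periodic in $s$, we put
$$
\cD B:=\dot B+\frac\im\hbar[\tau H+R,B]\ .
$$
The norm of $\cD B$ does not change if the equation and $B$ are
transformed by the same unitary family. Differentiating
$\tilde U^*B\tilde U$ one gets
\begin{equation}
\label{heis}
\|B(s)\tilde U(s,s')-\tilde U(s,s')B(s')\|\leq|s-s'|\sup\norma{\cD B}\ .
\end{equation}

\begin{definition}
Let $p\leq q$. A barrier of type $(p,q)$ with leak $\eta$ is a family
$B(s)$ as above, made of orthogonal projectors, such that for all $s$
$$
\norma{\cD B}\leq\eta\ ,\qquad\norma{(\uno-\Pi_q)B}\leq\eta\ ,\qquad
\norma{\Pi_p(\uno-B)}\leq\eta\ .
$$
\end{definition}

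\begin{remark}
\label{bar.1}
If $W$ is given by Theorem \ref{normal} and $j\in\Lambda$, then $\Pi_j$
is a barrier of type $(j,j)$ with leak $\sleq\epsilon^n/\hbar$.
\end{remark}

\subsection{Barriers at high energy}

Fix a large $\tau_0$, let $\tau\in[\tau_0,2\tau_0]$, and define for
$m\geq0$
\begin{equation}
\label{scales}
\mu:=\frac\hbar{\tau_0}\ ,\quad\rho_m:=2^{-m}\mu\ ,\quad
\hbar_m:=\hbar\rho_m^{l+1}\ ,\quad p_m:=\lfloor\hbar_m^{-1}\rfloor\ ,
\quad q_m:=3p_m\ .
\end{equation}
One has $\hbar_m\geq\rho_m^{l+2}$, $q_m<p_{m+1}$ and, for $\tau_0$
large, $\max\Lambda<p_0$.

\begin{lemma}
\label{high}
For every $n_0$ there are barriers $B_m$ of type $(p_m,q_m)$ with leak
$\sleq\rho_m^{n_0}$, uniformly in $m\geq0$. Moreover
\begin{equation}
\label{high.1}
\|\dot\Pi_{p_m}\|+\|\dot\Pi_{q_m}\|\sleq\rho_m^{-l-2}\ ,\qquad
\lambda_{q_m}\sleq\rho_m^{-2l}\ ,\qquad
\lambda_{p_m}-\lambda_{p_m-1}\sgeq\tau_0\ .
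\end{equation}
\end{lemma}

\proof Write $\rho=\rho_m$. The dilation $x=y/\rho$ changes $H$ into
$\rho^{-2l}(-\hbar_m^2\partial_{yy}+V_\rho)$, where
$V_\rho:=\sum_ka_k\rho^{2l-k}y^k$. So it changes \eqref{slow} into the
same equation with $V,\hbar,\epsilon$ replaced by $V_\rho$, $\hbar_m$
and $\epsilon_m:=\epsilon\rho^{l-1}\leq\rho$. The threshold $I_*$
becomes $\rho^{l+1}I_*$, which is less than $1/4$ for $\tau_0$ large.

We apply Sect.~\ref{nf} to the rescaled equation, with the interval
$[1/2,3]$. Since $V_\rho$ is smooth in $\rho$ up to $\rho=0$, the
constants do not depend on $\rho$. Corollary \ref{berry}, \eqref{BS}
and \eqref{gap} give \eqref{high.1}, because
$\hbar_m\rho^{-2l}=\hbar\rho^{1-l}\geq\tau_0$. They also give
$\lambda_{p_m}\sgeq\rho^{-2l}$.

Let $W_m$ be the family given by Theorem \ref{normal} for the rescaled
equation, with $n=n_0+l+2$, written in the variable $x$. By
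\eqref{leak} and \eqref{W3}, $W_m\Pi_{2p_m}W_m^*$ is a barrier for
\eqref{slow}, of type $(p_m,q_m)$ and with leak $\sleq\rho^{n_0}$. By
\eqref{W2}, $W$ commutes with $\Pi_{p_m}$ and $\Pi_{q_m}$ up to
$O(\rho^{n_0})$. So we can take $B_m:=W^*W_m\Pi_{2p_m}W_m^*W$. \qed

\subsection{KAM tori as barriers}

Remark \ref{bar.1} is useless when $\hbar\to0$ at fixed $\epsilon$. In
that regime we use the twist condition. Let $\cK\subset(I_*,\infty)$ be
a compact interval which contains $\cJ$ in its interior and on which
\eqref{twist} holds.

\begin{theorem}
\label{kambar}
Let $W=\uno$. There exists $C_0$ such that, for $\epsilon$ small,
$\hbar\leq\epsilon^8$ and $I_1\in\cK$, there is a barrier of type
$(p,q)$ with
$$
|\hbar p-I_1|\leq C_0\epsilon\ ,\qquad|\hbar q-I_1|\leq C_0\epsilon\ ,
$$
whose leak is $O(\hbar^\infty)$, uniformly in $\epsilon$ and $I_1$.
\end{theorem}

\proof \emph{Step 1: straightening the torus.} Let
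$\nu:=(x^2+\xi^2)/2$ and $\hat\nu:=\Op(\nu)$. Let $\gamma$ and $\omega$
be the invariant torus and the frequency given by Lemma \ref{arnold}.
Let $I_0$, $k_t$, $\kappa_s^t$ be given by Lemma \ref{straight}, and
let $\cW=\cW_1(s)$ be the corresponding operator of (S3). By
\eqref{trasf} and (S3), $\psi=\cW\varphi$ changes $\tau H$ into
$\Op(P+\tau\hbar^2r)$, with $r$ bounded in $\sS$ and
$$
P:=\tau h\circ\kappa_s^1-\int_0^1\dot k_t\circ\kappa^t_s\,dt\ .
$$
This is the classical Hamiltonian in the coordinates defined by
$\kappa^1_s$. In these coordinates the circle $\nu=I_0$ is invariant
and rotates with angular velocity $\omega(s)$. Hence
$dP=\omega(s)\,d\nu$ on the circle, and
$$
P=c_0(s)+\omega(s)(\nu-I_0)+\tau(\nu-I_0)^2b\ .
$$
Call a symbol tempered if, for some $M$, all its derivatives are
$\sleq(1+\nu)^M$. Since $P/\tau-h$ is bounded in $C_c^\infty$, the
symbol $b$ is tempered. If $a$ is tempered and $C$ is fixed, then
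$\|\Op(a)\uno_{\{\hat\nu\leq C\}}\|\sleq1$.

Put $\sN:=\hat\nu/\hbar-\frac12-\lfloor I_0/\hbar\rfloor$. Its
eigenvalues are simple and integer, and we denote by $v_m$ the
normalized eigenvector with eigenvalue $m$. Up to a scalar function of
$s$, which does not affect commutators, the new equation is
$$
\im\dot\varphi=(\omega(s)\sN+\sR(s))\varphi\ ,\qquad
\sR:=\frac\tau\hbar\Op\left((\nu-I_0)^2b+\hbar^2r\right)\ .
$$
Let $L:=\lfloor\hbar^{-1/8}\rfloor$, and let $\sQ_-,\sQ,\sQ_+$ be the
projectors on $\sN<-L$, $|\sN|\leq L$, $\sN>L$. By symbolic calculus
$$
\Op((\nu-I_0)^2b)=\Op(b)(\hat\nu-I_0)^2+\hbar\Op(b')(\hat\nu-I_0)
+\hbar^2\Op(b'')\ ,
$$
with $b',b''$ tempered. Since $\nu$ is quadratic, $\im\ad_\sN$ acts on
Weyl symbols exactly as the derivative along the flow of $\nu$, so it
preserves the form of $\sR$. Using $\tau\leq\hbar^{-1/8}$ we get, for
all $k\geq0$,
\begin{equation}
\label{R.1}
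\|(\ad_\sN^k\sR)\sQ\|\sleq\tau\hbar L^2\sleq\hbar^{5/8}\ ,\qquad
\|(\ad_\sN^k\sR)(\sQ_-+\sQ)\|\sleq\frac\tau\hbar\ .
\end{equation}

\emph{Step 2: Floquet states near the torus.} Let $u(s)$ be the
propagator of $\omega\sN+\sQ\sR\sQ$ on the range of $\sQ$, with
$u(0)=\uno$, and let $\alpha(s):=\int_0^s\omega$. By \eqref{R.1},
Duhamel's formula and induction on $k$, one has for $s\in[0,1]$
$$
\|u(s)-e^{-\im\alpha(s)\sN}\|\sleq\hbar^{5/8}\ ,\qquad
\|\ad_\sN^ku(s)\|\sleq\hbar^{5/8}\ ,\quad k\geq1\ .
$$
Since $\alpha(1)/2\pi$ is the golden mean modulo $1$, the numbers
$e^{-\im\alpha(1)m}$, $|m|\leq L$, are at mutual distance at least
$3c/L$, with $c>0$. On the circle of radius $c/L$ around any of them
the resolvent of $u(1)$ is $O(L)$, and $L\hbar^{5/8}\leq\hbar^{1/2}$.
Let $\pi_m$ be the corresponding Riesz projector of $u(1)$. The
orthogonal projectors $\pi_m(s):=u(s)\pi_mu(s)^*$ have rank one, are
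periodic in $s$, and their sum is $\sQ$. By the Leibniz rule,
$$
\norma{\pi_m(s)v_m-v_m}\sleq\hbar^{1/2}\ ,\qquad
\|\ad_\sN^k\pi_m(s)\|\sleq1\ .
$$
The vector $\pi_m(s)v_m$ spans the range of $\pi_m(s)$, and
$(\sN-m)^k\pi_m(s)v_m=(\ad_\sN^k\pi_m(s))v_m$. Therefore
\begin{equation}
\label{loc}
\|(\sN-m)^k\pi_m(s)\|\sleq1\qquad\text{for all }k\ .
\end{equation}

\emph{Step 3: the leak.} Put $\pi_-:=\sum_{m\leq0}\pi_m(s)$,
$\pi_+:=\sQ-\pi_-$ and $\sB:=\sQ_-+\pi_-$. By construction
$\dot\sB+\im[\omega\sN+\sQ\sR\sQ,\sB]=0$. Hence
$B:=\cW\sB\cW^*$ fulfills
$$
\norma{\cD B}=\norma{(\uno-\sB)(\sR-\sQ\sR\sQ)\sB}\leq
\norma{\sQ_+\sR\sQ_-}+\norma{\sQ_+\sR\pi_-}+\norma{\pi_+\sR\sQ_-}\ .
$$
By \eqref{loc} and \eqref{R.1} we can replace $\pi_-$ by
$\uno_{\{\sN\leq L/2\}}\pi_-$ and $\pi_+$ by
$\pi_+\uno_{\{\sN\geq-L/2\}}$, with an error $O(\hbar^\infty)$. Then in
each term $\sR$ connects spectral intervals of $\sN$ at distance at
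least $L/2$. By \eqref{R.1} and Lemma \ref{sylv}, each term is
$\sleq\tau\hbar^{-1}L^{-k}$ for all $k$. So
$\norma{\cD B}=O(\hbar^\infty)$.

\emph{Step 4: the type.} Let $\sigma$ be a smooth nondecreasing
function, with $\sigma(I)=I$ near $\cK$ and $\sigma'$ compactly
supported in $(I_*,\infty)$. By (S2), which holds also for $\hat\nu$,
and by (S3), the operators
$$
G_1:=\sigma(I(H,s))\ ,\qquad G_2:=\cW\sigma(\hat\nu)\cW^*
$$
have symbols $g_1=\sigma(I(h,s))+O(\hbar)$ and
$g_2=\sigma(\nu\circ(\kappa_s^1)^{-1})+O(\hbar)$, bounded with all
their derivatives. The map $\kappa^1_s$ is uniformly Lipschitz and
sends the disc $\nu\leq I_0$ onto the region enclosed by
$\gamma(s,\cdot)$. On this curve $I(h,s)=I_0+O(\epsilon)$. Thus, for a
suitable $C$, the sets $\{g_2\leq I_0+2\epsilon\}$ and
$\{g_1\geq I_0+C\epsilon\}$ are disjoint.

Take $u_2$ equal to $1$ below $I_0+\epsilon$ and to $0$ above
$I_0+2\epsilon$. Take $u_1$ equal to $0$ below $I_0+C\epsilon$ and to
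$1$ above $I_0+(C+1)\epsilon$. As $\epsilon\geq\hbar^{1/8}$, they can
be chosen as in (S4), so that $u_1(G_1)u_2(G_2)=O(\hbar^\infty)$. Now
$B=u_2(G_2)B$, because $\hbar(L+1)\leq\epsilon$. By \eqref{BS} on a
neighbourhood of $\cK$, one has $\uno-\Pi_q=(\uno-\Pi_q)u_1(G_1)$ for
$q:=\lceil(I_0+(C+2)\epsilon)/\hbar\rceil$. Hence
$(\uno-\Pi_q)B=O(\hbar^\infty)$. The same argument for the exterior of
the disc gives $\Pi_p(\uno-B)=O(\hbar^\infty)$ for
$p:=\lfloor(I_0-(C+2)\epsilon)/\hbar\rfloor$. Since
$|I_0-I_1|\sleq\epsilon$, the proof is complete. \qed

\section{Nonresonance and confinement}\label{nonres}

For $p<q$ put $\Pi_{p,q}:=\Pi_q-\Pi_p$ and consider the Hermitian
matrix
\begin{equation}
\label{K}
K_{jk}(s,\tau):=\frac\tau\hbar\lambda_j\delta_{jk}+\frac1\hbar
\langle e_j,Re_k\rangle+\im\langle\dot e_j,e_k\rangle\ ,\qquad
p\leq j,k<q\ .
\end{equation}
The scalar product is linear in the second argument. We denote by
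$M_{p,q}(\tau)$ the time one propagator of $\im\dot c=Kc$, and by
$\cU:=\tilde U(1,0)$ that of \eqref{new}. The matrices $M_{p,q}$ are
smooth in $\tau$ and do not depend on the barriers. For this reason no
regularity of the barriers in $\tau$ is needed.

\subsection{An estimate independent of the number of periods}

\begin{definition}
A shell of type $(p,q)$ with leak $\eta$ is a smooth periodic family
$D(s)$ of selfadjoint operators with Schwartz kernel such that
$\norma D\leq1$, $\norma{\cD D}\leq\eta$ and
$\norma{(\uno-\Pi_{p,q})D}\leq\eta$.
\end{definition}

A barrier of type $(p,q)$ is a shell of type $(0,q)$. If $B,B'$ are
barriers of types $(p,q)$, $(p',q')$, with $p\leq p'$, $q\leq q'$ and
leak $\eta$, then $B'-B$ is a shell of type $(p,q')$ with leak $4\eta$.

\begin{lemma}
\label{key}
Let $D,D'$ be shells of types $(p,q)$, $(p',q')$ with leak $\eta$.
Assume that the spectra of $M:=M_{p,q}$ and $M':=M_{p',q'}$ are at
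distance at least $\delta\in(0,1]$, and that $g\geq1$ is an upper bound
for $\norma R/\hbar$, $\|\dot\Pi_{p,q}\|$ and $\|\dot\Pi_{p',q'}\|$.
Then
$$
\sup_{n\in\Z}\norma{D'(0)\,\cU^nD(0)}\sleq\frac{g\sqrt q}{\delta}\,\eta\ .
$$
\end{lemma}

\proof Put $\cC(s)\varphi:=(\langle e_j(s),\varphi\rangle)_{p\leq j<q}$,
so that $\cC^*\cC=\Pi_{p,q}$. If $\varphi(s)$ solves \eqref{new}, then
$c:=\cC\varphi$ solves
$$
\im\dot c=Kc+\cC\Big(\im\dot\Pi_{p,q}+\frac R\hbar\Big)
(\uno-\Pi_{p,q})\varphi\ .
$$
By \eqref{heis}, $\|(\uno-\Pi_{p,q}(s))\tilde U(s,0)D(0)\|\leq2\eta$
for $s\in[0,1]$. So Duhamel's formula gives
$\cC(0)\cU D(0)=M\cC(0)D(0)+O(g\eta)$. By \eqref{heis} again,
$\norma{[\cU,D(0)]}\leq\eta$. Thus $Y:=\cC(0)D(0)$ and the analogous
operator $Y'$ fulfill
$$
MY=Y\cU+O(g\eta)\ ,\qquad M'Y'=Y'\cU+O(g\eta)\ .
$$
Consider the finite matrix $X:=Y'\cU^nY^*$. Since
$\cU\,\cU^n\cU^*=\cU^n$, we obtain
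$$
M'XM^*-X=O(g\eta)\ ,
$$
\emph{with an error independent of $n$}. In orthonormal eigenbases of
$M$ and $M'$, the map $X\mapsto M'XM^*-X$ multiplies each entry by a
number of modulus at least $\delta$. Using the Hilbert--Schmidt norm we
get $\norma X\sleq g\eta\sqrt q/\delta$. Finally
$D(0)=Y^*\cC(0)+O(\eta)$ and $D'(0)=\cC'(0)^*Y'+O(\eta)$. \qed

\subsection{Measure estimates}

We keep the notation \eqref{scales} and put $\beta:=2l+1$ and
$\delta_m:=\rho_m^{N+3\beta+2}$. We call a pair $(j,k)$
\emph{admissible} if
$$
j,k\in\Lambda\ ,\qquad j\leq k\ ,\qquad\hbar(k-j+1)\geq\tau_0^{-1}\ .
$$
We denote by $\cR(\tau_0)$ the set of the $\tau\in[\tau_0,2\tau_0]$ for
which one of the following holds:
\begin{align}
\label{res.0}
\dist\big({\rm spec}\,M_{0,j},\,{\rm spec}\,M_{k,q_1}\big)&<\delta_0
&&\text{for some admissible }(j,k)\ ,
\\
\label{res.m}
\dist\big({\rm spec}\,M_{0,q_{m-1}},\,{\rm spec}\,M_{p_m,q_{m+1}}\big)
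&<\delta_m&&\text{for some }m\geq1\ .
\end{align}

\begin{lemma}
\label{meas}
For $\tau_0$ large, $|\cR(\tau_0)|\sleq\mu^N$.
\end{lemma}

\proof Let $u(s)$ be the propagator of \eqref{K}. Then
$\im M_{p,q}^*\partial_\tau M_{p,q}=\int_0^1u^*(\partial_\tau K)u\,ds$,
and
$$
\hbar\,\partial_\tau K_{jk}=\lambda_j\delta_{jk}
-\epsilon^2\langle e_j,(\partial_\epsilon R)e_k\rangle\ .
$$
Since $R\in\cO$, it follows that
\begin{equation}
\label{vel}
\frac{\bar\lambda_p-C\tau_0^{-2}}\hbar\leq
\im M_{p,q}^*\partial_\tau M_{p,q}\leq
\frac{\bar\lambda_{q-1}+C\tau_0^{-2}}\hbar\ .
\end{equation}
For an admissible pair, \eqref{gap} gives
$\bar\lambda_k-\bar\lambda_{j-1}\sgeq\max\{\hbar,\tau_0^{-1}\}$. By
\eqref{high.1}, $\bar\lambda_{p_m}-\bar\lambda_{q_{m-1}-1}\sgeq\tau_0$.
So, for $\tau_0$ large, Lemma \ref{wegner} applies with $v\sgeq1$ to
each pair of matrices in \eqref{res.0} and \eqref{res.m}.

Assign the index $m=0$ to \eqref{res.0}. By \eqref{scales} and
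\eqref{high.1}, the sizes of the matrices and the product $v'\tau_0$ in
that lemma are $\sleq\rho_m^{-\beta}$. So each condition defines a set
of measure $\sleq\delta_m\rho_m^{-3\beta}=\rho_m^{N+2}$. The number of
admissible pairs is $\sleq\hbar^{-2}\leq\mu^{-2}$. Summing over the
pairs and over $m$ we get the result. \qed

\subsection{The confinement theorem}

We fix $n_0:=2N+5\beta+2$.

\begin{theorem}
\label{conf}
Let $\tau\in[\tau_0,2\tau_0]\setminus\cR(\tau_0)$. Let $B,B'$ be
barriers of types $(p,q)$, $(p',q')$ with leak $\sleq\mu^{n_0}$, where
$(q,p')$ is admissible and $q'\in\Lambda$. Then
$$
\sup_{s,s'\in\R}\|(\uno-B'(s))\tilde U(s,s')B(s')\|\sleq\mu^N\ .
$$
\end{theorem}

\proof By periodicity and \eqref{heis} it is enough to estimate
$(\uno-B')\cU^nB$ for $n\in\Z$, with all the families evaluated at
$s=0$. Let $B_m$ be the barriers of Lemma \ref{high}.

For $m\geq1$ apply Lemma \ref{key} to the shells $B_{m-1}$ and
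$B_{m+1}-B_m$. Their types are $(0,q_{m-1})$ and $(p_m,q_{m+1})$. By
\eqref{high.1} we can take $g\sleq\rho_m^{-\beta}$, and since
\eqref{res.m} does not hold,
$$
\norma{(B_{m+1}-B_m)\cU^nB_{m-1}}\sleq
\rho_m^{n_0-2\beta}\delta_m^{-1}=\rho_m^N\ .
$$
Moreover $\norma{(\uno-B_{m-1})\Pi_{p_0}}\sleq\rho_m^{n_0}$, and
$B_m\to\uno$ strongly. Summing over $m\geq1$ we get
$$
\norma{(\uno-B_1)\cU^n\Pi_{p_0}}\sleq\mu^N\ .
$$
Since $q\leq p_0$, we have $B=\Pi_{p_0}B+O(\mu^{n_0})$, and hence
$\norma{(\uno-B_1)\cU^nB}\sleq\mu^N$.

Now apply Lemma \ref{key} to the shells $B$ and $B_1-B'$, of types
$(0,q)$ and $(p',q_1)$. By Corollary \ref{berry} and \eqref{high.1} we
can take $g\sleq\mu^{-\beta}$. Since \eqref{res.0} does not hold,
$\norma{(B_1-B')\cU^nB}\sleq\mu^N$. The sum of the last two estimates
is the result. \qed

\section{End of the proofs}\label{end}

\noindent{\it Proof of Theorem \ref{m.1}.} Let $\tau_0$ run over the
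large powers of $2$. Given $\hbar$ and $\tau_0$, we choose $W$ as
follows.
\begin{itemize}
\item[(a)] If $\hbar\geq(2\tau_0)^{-8}$, $W$ is given by Theorem
  \ref{normal} with $n=9n_0+8$.
\item[(b)] If $\hbar<(2\tau_0)^{-8}$, $W=\uno$.
\end{itemize}
Let $\cE_\hbar$ be the set of the $\epsilon<\epsilon_*$ such that
$\epsilon^{-1}$ belongs to one of the sets $\cR(\tau_0)$. Item 1
follows by summing the estimate of Lemma \ref{meas} over
$\tau_0\geq(2\epsilon_0)^{-1}$.

Let $\epsilon\notin\cE_\hbar$ and $C_1:=4C_0+3$. We claim that, for all
$s,s'$,
\begin{equation}
\label{star}
\|(\uno-\Pi_k(s))\tilde U(s,s')\Pi_j(s')\|\sleq\mu^N\qquad
\text{if }j,k\in\Lambda\ ,\quad\hbar(k-j+1)\geq C_1\epsilon\ .
\end{equation}
In case (a) one has $\mu\sgeq\epsilon^9$. By Remark \ref{bar.1},
$\Pi_j$ and $\Pi_k$ are barriers with leak $\sleq\mu^{n_0}$. The pair
$(j,k)$ is admissible, since $2\epsilon\geq\tau_0^{-1}$, and Theorem
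\ref{conf} gives \eqref{star}.

In case (b) one has $\hbar\leq\epsilon^8$ and $\mu\geq\hbar^{9/8}$.
Apply Theorem \ref{kambar} with $I_1=\hbar j+C_0\epsilon$ and with
$I_1=\hbar k-C_0\epsilon$. We get barriers $B,B'$ with leak
$\sleq\mu^{n_0}$, whose types fulfill
$$
j\leq p\leq q\leq p'\leq q'\leq k\ ,\qquad\hbar(p'-q)\geq2\epsilon\ .
$$
Up to $O(\mu^{n_0})$ one has $\Pi_j=B\Pi_j$ and
$\uno-\Pi_k=(\uno-\Pi_k)(\uno-B')$. So Theorem \ref{conf} gives
\eqref{star} also in this case.

If $\hbar\leq\epsilon^9$ and $\epsilon$ is small we are in case (b),
where $\tilde U=U$. Hence \eqref{star} implies item 2.

We come to \eqref{perp}. Exchanging $s,s'$ and taking adjoints, one
sees that \eqref{star} holds also for
$\Pi_j(s)\tilde U(s,s')(\uno-\Pi_k(s'))$. Apply Lemma \ref{lip} to
$A=\tilde U(s,s')$, with $w:=\lceil C_1\epsilon/\hbar\rceil$. If $w=1$,
we can take $\alpha_d\sleq\mu^N$ for all $d\geq1$. If $w\geq2$, then
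$\hbar w\sleq\epsilon$, and we can take $\alpha_1=1$ and
$\alpha_d\sleq\mu^N$ for $d\geq2$. Since $d\sleq\hbar^{-1}$ and
$\hbar^{-2}\mu^N\sleq\epsilon^2$, in both cases
$$
\|f(\hat I(s))\tilde U(s,s')-\tilde U(s,s')f(\hat I(s'))\|\sleq
\epsilon\Lip f\ .
$$
As $U(s,s')=W(s)\tilde U(s,s')W(s')^*$, \eqref{perp} follows from
\eqref{W1}. \qed

\vskip10pt

\noindent{\it Proof of Theorem \ref{m.2}.} For fixed $\hbar$ we take
$\Lambda:=\{1,\dots,j+1\}$. Then \eqref{gap} holds, and Lemma \ref{hom}
holds starting from \eqref{hom.1} with $X'=0$, $z=0$, $F=Y$. For small
$\epsilon$ we are in case (a), where \eqref{twist} is not used, and
$C_1\epsilon\leq\hbar$. So \eqref{star} holds for all pairs of equal
indices in $\Lambda$. Since $\norma{W-\uno}\sleq\epsilon$, we get
$\norma{\Pi_i(s)U(s,s')-U(s,s')\Pi_i(s')}\sleq\epsilon$ for $i=j,j+1$.
The difference of these two projectors is the projector on $e_j$, and
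the result follows. \qed

\vskip10pt

\noindent{\it Proof of Corollary \ref{m.3}.} The function $E$ is
analytic in $I$ and in the coefficients $a_k$, so $\bar E$ is analytic
on $(I_*,\infty)$. By the scaling in the proof of Lemma \ref{high},
$\bar E(I)\sim cI^{2l/(l+1)}$ at infinity with $c>0$, so $\bar E$ is
not affine. Thus the zeros of $\bar E''$ are discrete in
$(I_*,\infty)$. It follows that $f$ is uniformly $\delta/3$-close to a
finite sum of functions, to each of which Theorem \ref{m.1} applies
with a suitable interval. Take the union of the exceptional sets and
decrease $\epsilon_*$. \qed

\appendix

\section{The classical tori}

We need Arnold's theorem with uniform bounds on the tori, so we recall
its proof. Put $S^1:=\R/2\pi\Z$, $\omega_0:=\pi(\sqrt5-1)$ and
$T_0(\theta,y):=(\theta+\omega_0+y,y)$. We use Moser's twist theorem
\cite{Mos62} in the following $C^\infty$ form, see \cite{Bos86,Yoc92}.

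\begin{theorem}
\label{moser}
There is a neighbourhood of $T_0$ in
$C^\infty(S^1\times[-1,1];S^1\times\R)$ in which every exact area
preserving map $T$ has a smooth embedded curve
$\ell_T:S^1\to S^1\times[-1,1]$ with
$T(\ell_T(\phi))=\ell_T(\phi+\omega_0)$. The map $T\mapsto\ell_T$ is
continuous in the $C^\infty$ topology, and
$\ell_{T_0}(\phi)=(\phi,0)$.
\end{theorem}

Let $(I,\theta)$ be the action angle variables of $h$ with frozen $s$,
with $\theta=0$ at the right turning point. They are smooth and
periodic in $s$. Given $I_1$, let $\gamma^0(s,\phi)\in\R^2$ be the
point with $I=I_1$ and $\theta=\phi$.

\begin{lemma}
\label{arnold}
For $\epsilon$ small and $I_1\in\cK$ there are smooth maps
$\gamma:\T\times S^1\to\R^2$ and $\omega:\T\to\R$ such that, with
$\alpha(s):=\int_0^s\omega$,
\begin{itemize}
\item[1.] $s\mapsto\gamma(s,\phi+\alpha(s))$ solves the Hamilton
  equations of $\tau h$, for every $\phi$;
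\item[2.] $\alpha(1)\in\omega_0+2\pi\Z$, $|\omega|\sleq\tau$, and
  $|I-I_1|\sleq\epsilon$ on $\gamma$;
\item[3.] $\gamma$ and $\epsilon\dot\gamma$ are bounded in
  $C^\infty(S^1)$, and $\gamma-\gamma^0\to0$ in $C^\infty(S^1)$ as
  $\epsilon\to0$, uniformly in $s$ and $I_1$.
\end{itemize}
\end{lemma}

\proof In the variables $(I,\theta)$ the Hamiltonian is
$\tau E(I,s)+a(I,\theta,s)$, with $a$ smooth and periodic \cite{Arn63}.
Since $\partial_IE>0$, we can make two steps of averaging over
$\theta$. They give a canonical transformation, periodic in $s$ and
$O(\epsilon)$-close to the identity in $C^\infty$, after which the
Hamiltonian is $\tau F(I,s)+\epsilon^2r(I,\theta,s)$. Here
$F=E+O(\epsilon)$ and $r=O(1)$ in $C^\infty$.

By \eqref{twist} there is $I_2=I_1+O(\epsilon)$ with
$\tau\bar F'(I_2)\in\omega_0+2\pi\Z$. Put
$\omega(s):=\tau\partial_IF(I_2,s)$ and introduce the variables
$(\vartheta,y)$ by $\theta=\vartheta+\alpha(s)$ and
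$I=I_2+\epsilon y/\bar F''(I_2)$. For $|y|\leq2$ and $s\in[0,1]$ the
equations are
\begin{equation}
\label{cl.1}
\dot\vartheta=\frac{\partial^2_IF(I_2,s)}{\bar F''(I_2)}\,y
+O(\epsilon)\ ,\qquad\dot y=O(\epsilon)\ ,
\end{equation}
where the errors are estimated with all their derivatives in
$(\vartheta,y)$. So in the variables $(\theta,y)$ the time one map is
$T=T_0+O(\epsilon)$ in $C^\infty$, and it is exact area preserving.

These maps form a bounded, hence relatively compact, subset of
$C^\infty$. For small $\epsilon$ its closure lies in the neighbourhood
of Theorem \ref{moser}. Thus the curves $\ell_T$ are bounded in
$C^\infty$ and tend to $\ell_{T_0}$. Define
$\gamma(s,\phi+\alpha(s))$ as the solution issued from $\ell_T(\phi)$,
written in the variables $(x,\xi)$. Then $\gamma$ is periodic in $s$,
since $\alpha(1)=\omega_0$ modulo $2\pi$. The estimates on $\gamma$
follow from \eqref{cl.1}, and the one on $\dot\gamma$ from item 1. \qed

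The area enclosed by $\gamma(s,\cdot)$ does not depend on $s$. We
denote it by $2\pi I_0$, so that $|I_0-I_1|\sleq\epsilon$.

\begin{lemma}
\label{straight}
There are real functions $k_t(x,\xi,s)$, smooth in $t\in[0,1]$ and
$s\in\T$ and supported in a fixed ball, with $k_t$ and
$\epsilon\dot k_t$ bounded in $C^\infty(\R^2)$, whose Hamiltonian flow
$\kappa_s^t$ in the time $t$ fulfills
$$
\kappa_s^1\big(\sqrt{2I_0}\cos\phi,-\sqrt{2I_0}\sin\phi\big)
=\gamma(s,\phi)\ .
$$
\end{lemma}

\proof Let $x_0\pm r$ be the turning points at the action $I_1$.
Between them $E-V$ is the product of $r^2-(x-x_0)^2$ and a positive
smooth function. Therefore
$$
\gamma^0(s,\phi)=\big(x_0+r\cos u(\phi),\,-b(\cos u(\phi))\sin
u(\phi)\big)\ ,
$$
where $b>0$, and $u$ is an increasing diffeomorphism of $\R$ with
$u(0)=0$, $u(\phi+2\pi)=u(\phi)+2\pi$. Every curve of this form is
embedded. Interpolating linearly between $(0,1,1,{\rm id})$ and
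$(x_0,r,b,u)$, we join the unit circle to $\gamma^0$ through
embeddings. We continue with the segment from $\gamma^0$ to $\gamma$,
which consists of embeddings by Lemma \ref{arnold}. We reparametrize
the path to make it smooth, and dilate each curve so that it encloses
the area $2\pi I_0$. The resulting path $\gamma_t(s,\cdot)$ joins the
circle of the statement to $\gamma(s,\cdot)$ and is periodic in $s$.

We look for $k_t$ whose Hamiltonian vector field equals
$\partial_t\gamma_t$ along $\gamma_t$. This prescribes $dk_t$ along the
curve. The integral of its tangential part is, up to a sign, the
$t$-derivative of the enclosed area, so it vanishes. Thus we can define
$k_t$ on the curve as the primitive which vanishes at $\phi=0$. We
extend it as an affine function of the normal coordinate, with the
prescribed slope, and cut it off in a tubular neighbourhood. The width
of the neighbourhood can be fixed, because the curves are close to a
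compact family of embeddings. The bounds follow from item 3 of Lemma
\ref{arnold}. \qed

\section{Some technical lemmas}

\begin{lemma}
\label{sylv}
Let $G$ be $H$ or $\sN$, let $A$ map $\sS$ into $\sS$, and put
$P_-:=\uno_{\{G\leq a\}}$, $P_+:=\uno_{\{G\geq b\}}$ with $a<b$. Then
$\norma{P_+AP_-}\leq(b-a)^{-k}\|(\ad_G^kA)P_-\|$ for all $k$.
\end{lemma}

\proof One has $P_+AP_-=\int_0^\infty e^{-tG}P_+[G,A]P_-e^{tG}\,dt$.
Hence $\norma{P_+AP_-}\leq(b-a)^{-1}\norma{P_+[G,A]P_-}$, and we
iterate. \qed

\begin{lemma}
\label{lip}
Let $Q_a$ be the blocks of width $w$, and let $A$ be a bounded operator
with $\norma{Q_a(s)AQ_b(s')}\leq\alpha_{|a-b|}$ for $a\neq b$. Then,
for $f$ as in Theorem \ref{m.1},
$$
\|f(\hat I(s))A-Af(\hat I(s'))\|\leq2\hbar\Lip f\,
\Big((w-1)\norma A+w\sum_{d}d\,\alpha_d\Big)\ ,
$$
where $d$ runs over the positive integers smaller than the number of
blocks.
\end{lemma}

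\proof The sequence $f_j:=f(\hbar(j+\frac12))$ is constant for
$j<\min\Lambda$ and for $j\geq\max\Lambda$. On each block we replace it
by its value at the first index of the block. This changes $f(\hat I)$
by at most $(w-1)\hbar\Lip f$. The new values $F_a$ fulfill
$|F_a-F_b|\leq w\hbar|a-b|\Lip f$. The new commutator is the sum over
$d\neq0$ of the operators
$\sum_a(F_{a+d}-F_a)Q_{a+d}(s)AQ_a(s')$. By orthogonality, the norm of
each of them is the largest norm of its terms. \qed

\begin{lemma}
\label{wegner}
For $i=1,2$, let $M_i(\tau)$ be a $C^1$ family of unitary matrices of
size $n_i$, defined on an interval of length $\tau_0$, with
$a_i\leq\im M_i^*\partial_\tau M_i\leq b_i$. Assume $v:=a_2-b_1>0$ and
put $v':=b_2-a_1$. Then
$$
\big|\{\tau\ :\ \dist({\rm spec}\,M_1,{\rm spec}\,M_2)<\delta\}\big|
\leq C\,\delta\,n_1n_2\,\frac{1+v'\tau_0}{v}\ ,
$$
with an absolute constant $C$.
\end{lemma}

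\proof Let $M$ be the tensor product of $M_2$ and of the complex
conjugate of $M_1$. Then $G:=\im M^*\partial_\tau M$ fulfills
$v\leq G\leq v'$. The set to be estimated is the one where $M$ has an
eigenvalue at distance less than $\delta$ from $1$.

Write the eigenvalues of $M$ as $e^{-\im\vartheta}$ and, for a smooth
$2\pi$-periodic function $g(\vartheta)$, let $g[M]$ be the
corresponding function of $M$. One has
$\partial_\tau\tr g[M]=\tr(g'[M]G)$, as one checks on
$g=e^{\im k\vartheta}$. Take $g\geq0$, equal to $1$ where
$|e^{\im\vartheta}-1|<\delta$, with mean value $g_0\leq C\delta$. Let
$\Phi$ be the periodic primitive of $g-g_0$ with $\Phi(0)=0$, so that
$|\Phi|\leq4\pi g_0$. Then
$$
v\int\tr g[M]\,d\tau\leq\int\tr(g[M]G)\,d\tau
=g_0\int\tr G\,d\tau+\int\partial_\tau\tr\Phi[M]\,d\tau
\leq g_0n_1n_2(v'\tau_0+8\pi)\ .
$$
Since $\tr g[M]\geq1$ on the set under consideration, the lemma
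follows. \qed

\end{document}
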